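\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\rk}{\operatorname{rk}}

\title{The geography of Abelian fibered Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how large the Hodge numbers of a Calabi-Yau threefold fibered by Abelian surfaces can be. The possible values of $h^{2,1}$ are exactly $0,1,\dots,16$ and $19$, and one always has $h^{2,1}\le h^{1,1}\le 272$. For each $h^{2,1}\geq 2$ we find the largest possible $h^{1,1}$. It is given by the envelope of seven lines whose slopes come from Coxeter numbers.

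We also obtain the sharp bounds $0\le e(X)\le 540$ for the Euler characteristic and $24$ for the number of singular fibers. No hypothesis is made on the polarization, the singular fibers, or the existence of a section.
\end{abstract}

\maketitle

\section{Introduction: the geography and the singular fibers of Abelian fibrations.}

By a \emph{Calabi-Yau threefold (CY3)} we mean a smooth complex projective threefold $X$ with trivial canonical bundle and $b_1(X)=0$. We call it \emph{Abelian fibered} if there is a morphism $f:X\to\PP^1$ whose general fiber is an Abelian surface.

Bryan and Pietromonaco \cite{BP} used such fibrations to produce very small Hodge numbers: their banana nano-manifolds have $(h^{1,1},h^{2,1})=(4,0)$. Here we study the region which the whole class occupies in the Hodge plot.

\subsection{Geography}
Our answer is phrased in terms of the seven singular Kodaira fibers $F$ with finite monodromy. Let $r_F$ be the rank of the root system of $F$. Let $h_F$ be its Coxeter number, which is the sum of the multiplicities in $F$.
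\[
\begin{array}{c|ccccccc}
F& II&III&IV&I_0^*&IV^*&III^*&II^*\\ \hline
\text{root system}&\emptyset&A_1&A_2&D_4&E_6&E_7&E_8\\
r_F&0&1&2&4&6&7&8\\
h_F&1&2&3&6&12&18&30
\end{array}
\]
Define a convex function on $[0,\infty)$ by
\[
\Psi(D)=\max_F\; h_F\,(D-r_F).
\]

\begin{theorem}\label{thm:main}
Every Abelian fibered CY3 satisfies $h^{1,1}\le 272$ and
\begin{equation}\label{eq:main}
0\;\le\; h^{1,1}-h^{2,1}\;\le\;\Psi(19-h^{2,1}).
\end{equation}
The values taken by $h^{2,1}$ are exactly $0,1,\dots,16,19$. For each of these values other than $0$ and $1$, the upper bound in \eqref{eq:main} is attained:
\[
\setlength{\arraycolsep}{4pt}
\begin{array}{c|cccccccccccccccc}
h^{2,1}&2&3&4&5&6&7&8&9&10&11&12&13&14&15&16&19\\ \hline
\max h^{1,1}&272&243&214&185&156&127&98&69&46&35&30&25&23&21&20&19
\end{array}
\]
\end{theorem}

We also classify the threefolds at the two ends of this table. Recall that a \emph{Schoen manifold} is the fiber product of two rational elliptic surfaces with section whose singular fibers lie over disjoint sets \cite{Schoen}.

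\begin{theorem}\label{thm:ends}
Let $X$ be an Abelian fibered CY3.
\begin{enumerate}
\item If $h^{2,1}(X)\ge17$, then $X$ is birational over $\PP^1$ to a Schoen manifold, and its Hodge numbers are $(19,19)$.
\item If $e(X)>532$, then $X$ is birational over $\PP^1$ to the fiber product of two rational elliptic surfaces with exactly one common singular fiber, of type $II^*\times I_9$. Its Hodge numbers are $(272,2)$.
\end{enumerate}
In particular $0\le e(X)\le540$, and both bounds are sharp.
\end{theorem}

The pair $(272,2)$ is that of the mirror of the degree $18$ hypersurface in $\PP(1,1,1,6,9)$.

The problem of bounding the Euler characteristic of a fibered CY3 goes back to Hunt \cite{Hunt}, whose argument has gaps \cite[Remark 1.3]{Ohno}. Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} proved that fibered CY3s are bounded; see Xu \cite{Xu} for the existence of bounds without a fibration. These results give no numerical value in the Abelian case, and we know of no earlier complete proof of an explicit bound. The examples attaining our bounds are resolved fiber products of the kind studied by Schoen \cite{Schoen} and Burek-Cynk \cite{BC}, and we claim no novelty for them.

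For $h^{2,1}\le1$ we only obtain $h^{1,1}\le266+h^{2,1}$, which we do not expect to be sharp.

\begin{question}
What is the largest Picard number of a rigid Abelian fibered CY3?
\end{question}

\subsection{Singular fibers}
Oguiso asked whether the number of singular fibers of an Abelian fibered CY3 is bounded, and treated the case of potentially good reduction. Ohno \cite{Ohno} proved boundedness in general. We find the optimal bound.

\begin{theorem}\label{thm:24}
An Abelian fibered CY3 has at most $24$ singular fibers. A general Schoen manifold has exactly $24$.
\end{theorem}

Our main tool is a description of the components of an arbitrary singular fiber in terms of N\'eron models after base change (Proposition~\ref{prop:components}). It replaces a classification of degenerations by linear algebra with the monodromy. The same data appear in the motivic zeta functions of Halle and Nicaise \cite{HN1}. For a Kodaira-type classification of a special class of fibers, see Kim \cite{Kim}.

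We control the monodromy globally by two height inequalities. The first combines Zarhin's trick \cite{Zarhin} with the tropical moment inequality of de Jong and Shokrieh \cite{dJS}. That combination appears in Gao-Gu \cite{GG}, and Zarhin's trick is also used in \cite{Ohno,EFGMS}; we need a form with exact constants. The second uses the Borcherds products of Gritsenko, Poor and Yuen \cite{GPY}.

\subsection{Plan of the paper.}
Section~\ref{sec:neron} describes the fiber components, and Section~\ref{sec:hodge} expresses the Hodge numbers as sums of local terms. The height inequalities are proved in Section~\ref{sec:height} and the local terms are estimated in Section~\ref{sec:local}. We prove \eqref{eq:main} in Section~\ref{sec:proof} and Theorem~\ref{thm:ends} in Section~\ref{sec:ends}. Appendix~\ref{app} gives the examples.

\section{Singular fibers and N\'eron models}\label{sec:neron}

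Fix an Abelian fibered CY3 $f:X\to\PP^1$ and a nowhere vanishing $3$-form $\Omega$. The generic fiber is a torsor under an Abelian surface $A$ over $K=\CC(\PP^1)$. Let $V\cong\ZZ^4$ be the first homology of a smooth fiber, with its monodromy action.

Let $v\in\PP^1$, with fiber $X_v$ and local coordinate $t$. Let $T=T_v$ be the local monodromy and $N=N_v$ the logarithm of its unipotent part, so that $N^2=0$. Let $K_v$ be the fraction field of the henselian local ring at $v$. Put $K_v(n)=K_v(s)$ with $s^n=t$, and let $\cA(n)$ be the N\'eron model of $A$ over $K_v(n)$.

For sufficiently divisible $n$, the identity component of the special fiber of $\cA(n)$ is a fixed semi-Abelian surface whose torus has dimension $\rk N$. A suitable generator of inertia acts on its Lie algebra with eigenvalues $e^{2\pi i\alpha_1},e^{2\pi i\alpha_2}$. The rational numbers $0\le\alpha_1\le\alpha_2<1$ are the \emph{jumps}. We call a jump \emph{toric} or \emph{Abelian} according to the part of the semi-Abelian surface it comes from. We use the following facts \cite{Edixhoven,HN1,HN2}, \cite[Exp.~IX, \S11]{SGA7}.
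\begin{itemize}
\item[(N1)] A generating invariant $2$-form on $\cA(1)$ has a pole of order $\lfloor n\alpha_1\rfloor+\lfloor n\alpha_2\rfloor$ along the special fiber of $\cA(n)$.
\item[(N2)] The eigenvalues of $T$ are $e^{\pm2\pi i\alpha_1},e^{\pm 2\pi i\alpha_2}$. The Lie algebra of the Abelian part of the special fiber of $\cA(n)$ is, equivariantly, the sum of the eigenlines of those Abelian jumps with $n\alpha_i\in\ZZ$.
\item[(N3)] The component group $\Phi(n)$ of $\cA(n)$ is the torsion subgroup of $V/(T^n-1)V$. A generator of $\mu_n$ acts on it by $T$.
\end{itemize}

Call $n$ \emph{split} if $X$ has a $K_v(n)$-point. This holds for all sufficiently divisible $n$. For split $n$ the torsor has a N\'eron model $\cX(n)\cong\cA(n)$, with an action of $\mu_n$. Put
\[
\beta_v=\alpha_1+\alpha_2,\qquad J_v=\{n\ge1:\ n-\lfloor n\alpha_1\rfloor-\lfloor n\alpha_2\rfloor=1\}.
\]

\begin{proposition}\label{prop:components}
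We have $\beta_v<1$, and $\Omega/dt$ generates the invariant $2$-forms on $\cA(1)$. The multiplicities occurring in $X_v$ are the split $n\in J_v$. For such $n$, the components of multiplicity $n$ correspond bijectively to the $\mu_n$-orbits of components of the special fiber of $\cX(n)$.

If an orbit has length $\ell$, the irregularity of (a resolution of) the corresponding component is the number of Abelian jumps with $\ell\alpha_i\in\ZZ$.
\end{proposition}

\begin{proof}
Write $\Omega=dt\wedge\omega$ and let $e$ be the order of the invariant form $\omega$ on $\cA(1)$. Set
\[
a(n)=n(1+e)-\lfloor n\alpha_1\rfloor-\lfloor n\alpha_2\rfloor .
\]
Let $n$ be split and let $C$ be a component of the special fiber of $\cX(n)$. By (N1), $\Omega=ns^{n-1}ds\wedge\omega$ has order $a(n)-1$ along $C$. Since $X$ is proper, the map $\cX(n)\dashrightarrow X$ is defined at the generic point of $C$. Thus $a(n)\ge1$, with equality exactly when the map is \'etale there. In that case $C$ dominates a component of $X_v$ of multiplicity $n$.

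Conversely, let $Z\subset X_v$ be a component of multiplicity $n$. Normalize the base change of $X$ by $t=s^n$. Above the generic point of $Z$, the result is \'etale over $X$ and smooth over the $s$-line. So $n$ is split, and the N\'eron mapping property gives a birational morphism from this smooth locus to $\cX(n)$. As $\Omega$ does not vanish above the generic point of $Z$, we get $a(n)=1$, and the morphism is an open immersion there.

The components $C$ dominating $Z$ are therefore precisely the extensions of the valuation of $Z$ to a Galois extension with group $\mu_n$. They form one orbit, and $Z$ is birational to the quotient of $C$ by its stabilizer. Since $C$ is a torsor under an extension of an Abelian variety by a linear group, (N2) gives the irregularity.

It remains to find $e$. For sufficiently divisible $n$ we have $1\le a(n)=n(1+e-\beta_v)$. So $e\ge0$ and $\beta_v<1+e$. If $e\ge1$, then $a(n)\ge\sum_i(n-\lfloor n\alpha_i\rfloor)\ge2$ for all $n$, and $X_v$ would have no components. Hence $e=0$.
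\end{proof}

We record three consequences.

First, if $T=1$ then $X_v$ is smooth. Indeed $J_v=\{1\}$, so $X$ is birational to the Abelian scheme $\cA(1)$ near $v$. The map is a morphism because the target has no rational curves in its fibers. It is \'etale because it preserves $\Omega$, and so it is an isomorphism.

Second, the order of the torsor in $H^1(K_v,A)$ divides every split $n$. So if $X$ has no $K_v$-point, the multiplicities of $X_v$ have a common prime factor.

Third, the Hodge line bundle of the N\'eron model of $A$ is the tangent bundle of $\PP^1$. The \emph{stable height} $\lambda$ of $A$ is the degree of the Hodge line bundle on a semistable cover, divided by the degree of the cover. By (N1),
\begin{equation}\label{eq:lambda}
\lambda=2-\sum_v\beta_v .
\end{equation}
From now on $v$ runs over the points with singular fiber.

\section{Hodge numbers and monodromy}\label{sec:hodge}

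Let $m_v$ be the number of components of $X_v$ and $Q_v$ the sum of their irregularities. Let $b_v\in\{0,1\}$ be the number of Abelian jumps equal to $0$, and let $c_v=\rk(T_v-1)$. Define
\[
\gamma_v=Q_v-b_v+\begin{cases}1&\text{if }\alpha_1=\alpha_2,\\2&\text{otherwise,}\end{cases}
\qquad\qquad \chi_v=m_v-1+c_v-\gamma_v .
\]
Let $\rho$ be the dimension of the monodromy invariants in $H^2$ of a smooth fiber. These classes come from $H^2(X)$ and $h^{2,0}(X)=0$, so $\rho$ is the Picard number of $A$ over $K$.

\begin{proposition}\label{prop:hodge}
We have $\sum_v c_v\ge8$ and
\[
h^{2,1}(X)=\rho-7+\sum_v\gamma_v,\qquad h^{1,1}(X)-h^{2,1}(X)=\sum_v\chi_v .
\]
\end{proposition}

\begin{proof}
Let $\mathcal H^i$ be the direct image on $\PP^1$ of the local system $R^if_*\QQ$ from the smooth locus. By the decomposition theorem (see \cite{KL}), $Rf_*\QQ$ is the sum of the $\mathcal H^i[-i]$ and of skyscrapers $P^i_v[-i]$. Here $P^i_v$ is pure of weight $i$ and dual to $P_v^{6-i}$. So only $i=2,3,4$ occur, and $\dim P_v^2=\dim P^4_v=m_v-1$.

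The weight $3$ graded piece of $H^3(X_v)$ is $H^3$ of a resolution, which has dimension $2Q_v$. That of the invariant part of the limit $H^3$ has dimension $2b_v$. Hence $\dim P^3_v=2(Q_v-b_v)$.

Since $b_1(X)=0$, the sheaves $\mathcal H^1\cong\mathcal H^3$ have no $H^0$ or $H^2$. Their Euler characteristic and that of $\mathcal H^2$ give
\[
h^1(\mathcal H^1)=\sum_v c_v-8,\qquad h^1(\mathcal H^2)=2\rho-12+\sum_v\left(6-\dim(\Lambda^2V_\QQ)^{T_v}\right).
\]
The eigenvalues of $T$ on $\Lambda^2V$ are $1$, $1$, $e^{\pm2\pi i\beta_v}$ and $e^{\pm2\pi i(\alpha_2-\alpha_1)}$. Using $\beta_v<1$ and $N^2=0$, we see that the invariants have dimension $4$ if $\alpha_1=\alpha_2$, and $2$ otherwise. The formulas now follow from
\[
h^{1,1}=1+h^1(\mathcal H^1)+\rho+\sum_v(m_v-1),\qquad 2+2h^{2,1}=h^1(\mathcal H^2)+\sum_v\dim P^3_v .\qedhere
\]
\end{proof}

For instance, a banana fiber has $\gamma_v=\chi_v=1$. With $\rho=3$ and four such fibers we recover the Hodge numbers $(4,0)$ of \cite{BP}.

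\section{Two height inequalities}\label{sec:height}

\subsection{The size of a degeneration.}
A primitive polarization of $A$ gives a symplectic form $\psi$ on $V$ of type $(1,d)$. Write $L^*$ for the dual of a lattice $L\subset V_\QQ$. For $N'\in\mathfrak{sp}(V_\QQ)$ with image $W$, put
\[
\delta(L,N')=\frac{\covol(N'L)}{\covol(L\cap W)},\qquad \delta(L,0)=1.
\]
This is the product of the non-zero elementary divisors of $N'$ on $L$. It is unchanged if $L$ is rescaled or replaced by $L^*$.

We set $\delta_v=\delta(V,N_v)$. If $\rk N_v=2$, the jumps come from an element of finite order in $GL_2(\ZZ)$. Since $\beta_v<1$, they are $(0,0)$ or $(0,\frac12)$. In the second case, let $N^+$ equal $N$ on $\ker(T-1)^2$ and $0$ on $\ker(T+1)^2$, and put $k_v=\delta(V,N^+)$. Define
\[
\kappa_v=\begin{cases}
0&N_v=0,\\
\delta_v&\rk N_v=1,\\
1.69\sqrt{\delta_v}&\rk N_v=2,\ \beta_v=0,\\
\max(1.69\sqrt{\delta_v},\,k_v)&\rk N_v=2,\ \beta_v=\frac12 .
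\end{cases}
\]

\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item There is a monodromy invariant lattice $V'\subset V_\QQ$, polarized of type $(1,d')$ with $d'$ squarefree, such that $\delta(V',N')\ge\delta(V,N')$ for all $N'$.
\item If $N'$ preserves a decomposition $V_\QQ=U_1\oplus U_2$ and $V_1=V\cap U_1$, then $\delta(V,N')\le\delta(V_1,N')\,\delta(V/V_1,N')$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For any two lattices we have
\[
N'(L_1\cap L_2)\subset N'L_1\cap N'L_2,\qquad (L_1+L_2)\cap W\supset L_1\cap W+L_2\cap W.
\]
The product of the covolumes of two lattices equals that of their sum and intersection. Hence $\delta(L_1\cap L_2)\,\delta(L_1+L_2)\ge\delta(L_1)\,\delta(L_2)$.

Write $d=c^2d'$ with $d'$ squarefree, and take $L_1=V$, $L_2=cV^*$ and $V'=L_1\cap L_2$. Then $L_1+L_2=c(V')^*$, so $\delta(V')^2\ge\delta(V)^2$. In a symplectic basis one sees that $\psi/c^2$ has type $(1,d')$ on $V'$.

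(2) Compute both covolumes as a product over $W\cap U_1$ and the quotient. We have $N'V\cap U_1\supset N'V_1$, and the image of $V\cap W$ in $V_\QQ/U_1$ lies in $V/V_1$. Both inclusions work in the stated direction.
\end{proof}

\subsection{The general inequality.}
Let $M$ be the homology of a principally polarized Abelian variety over $K$, of dimension $g$ and stable height $\lambda_M$. For the right choice of sign, $B_N(x)=\pm\psi(x,Nx)$ is positive semidefinite for each $N=N_v$. Set
\[
I(M,N)=\int_{M_\RR/M}\ \min_{n\in M}B_N(x+n)\,dx ,
\]
with total measure $1$. The next lemma is due to de Jong and Shokrieh \cite{dJS}. We include a short proof to fix the constant.

\begin{lemma}\label{lem:theta}
$\lambda_M\ge\sum_v I(M,N_v)$.
\end{lemma}

\begin{proof}
Both sides scale by the degree under base change, so we may pass to a curve over which the reduction is semistable. On the Siegel upper half space put
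\[
u(\tau)=\int_{[0,1]^{2g}}\log\Big|\sum_{n\in\ZZ^g}e^{\pi i(n+a)^t\tau(n+a)+2\pi i(n+a)^tb}\Big|\,da\,db .
\]
This is finite and plurisubharmonic. The function $u+\frac14\log\det\operatorname{Im}\tau$ is the average of $\log\|\theta\|$ over the Abelian variety, so it is invariant under $\operatorname{Sp}_{2g}(\ZZ)$. Thus $\|dz_1\wedge\dots\wedge dz_g\|=e^{-2u}$ defines a semipositive metric on the Hodge line bundle.

Near a degenerate fiber, $\tau=\frac{\log t}{2\pi i}B+(\text{holomorphic})$ with $B$ the matrix of $B_N$, and $dz_1\wedge\dots\wedge dz_g$ generates the bundle. For small $t$ we have $\operatorname{Im}\tau\ge(-\frac1{2\pi}\log|t|-C)B+C^{-1}\mathrm{Id}$ with a constant $C>0$. Estimating the sum termwise gives $2u\le I(M,N)\log|t|+O(1)$. So the curvature is a positive measure on the complete curve, with mass at least $I(M,N)$ at this point. Its total mass is the degree.
\end{proof}

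\begin{proposition}\label{prop:12}
$\sum_v\kappa_v\le12\lambda$.
\end{proposition}

\begin{proof}
The stable height is an isogeny invariant, so by Lemma~\ref{lem:lattice} we may assume that $d$ is squarefree. Then there are integers with $a^2+b^2\equiv-1 \pmod d$. Following Zarhin, let $\sigma=\left(\begin{smallmatrix}a&-b\\b&a\end{smallmatrix}\right)$ and
\[
M=\{(x,y)\in (V^*)^2\oplus(V^*)^2:\ y-\sigma x\in V^2\}\;\cong\;(V^*)^2\oplus V^2 .
\]
The form $\psi^{\oplus4}$ is integral on $M$, since $d\,\psi(V^*,V^*)\subset\ZZ$. It is unimodular by a comparison of covolumes. So $M$ is principally polarized and $\lambda_M=4\lambda$. By Lemma~\ref{lem:theta} it suffices to show that $3I(M,N_v)\ge\kappa_v$.

The form $B_{N'}$ on $M/\ker N'$ has determinant $\delta(M,N')=\delta(V,N')^4$. Suppose that $N'$ has rank one on $V$, with $B_{N'}\geq 0$ and $\delta(V,N')=k$. Then $N'/k$ is integral on $V$ and on $V^*$, hence on $M$. So $B_{N'}/k$ is a positive unimodular integral form of rank $4$, which must be the sum of four squares. Thus $I(M,N')=4k/12$. This settles the case $\rk N_v=1$. It also gives $3I(M,N_v)\ge k_v$ when $k_v$ is defined, because $B_{N}\ge B_{N^+}$.

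If $\rk N_v=2$, then $I(M,N_v)$ is the mean of $|x|^2$ over a Voronoi cell of volume $\delta_v^2$ in $\RR^8$. This is at least the mean $\frac45R^2$ over the ball of volume $\pi^4R^8/24=\delta_v^2$. Hence
\[
3I(M,N_v)\ge\tfrac{12}{5\pi}\,24^{1/4}\sqrt{\delta_v}>1.69\sqrt{\delta_v}.\qedhere
\]
\end{proof}

We define the \emph{weight} and the \emph{defect} of a singular fiber by
\[
\epsilon_v=12\beta_v+\kappa_v,\qquad D_v=\epsilon_v-\gamma_v .
\]
Equation~\eqref{eq:lambda} and Propositions~\ref{prop:hodge} and~\ref{prop:12} give
\begin{equation}\label{eq:budget}
\sum_v\epsilon_v\le24,\qquad\qquad \sum_vD_v\le17+\rho-h^{2,1}.
\end{equation}

\subsection{An improvement for generic fibers of Picard number one.}

\begin{proposition}\label{prop:10}
Suppose that $\rho=1$, that some $N_v$ has rank one, and that $\alpha_2-\alpha_1=\frac12$ for at most one $v$. Let $\nu$ be the number of points with $\rk N_v=2$ and $\beta_v=0$. Then
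\[
\nu+\sum_{\rk N_v=1}\delta_v\le10\lambda .
\]
\end{proposition}

\begin{proof}
We first show that $A_{\overline K}$ has Picard number one. If it is simple, its endomorphism algebra acts faithfully on the character space of a one-dimensional torus, and so equals $\QQ$. If it is not simple, it contains exactly two elliptic curves, since only one factor is potentially multiplicative at the given point. As $\rho=1$, Galois exchanges them. The resulting double cover of $\PP^1$ has at least two branch points. At each of them inertia exchanges two lines in the Lie algebra, so $\alpha_2-\alpha_1=\frac12$. This was excluded.

By Lemma~\ref{lem:lattice} we may assume that $d$ is squarefree. Write $2d=a_1^2+\dots+a_\ell^2$ with $a_i\ge1$ and $2\le\ell\le4$, using Lagrange's theorem (and $4=1+1+1+1$ if $d=2$). Then $\eta^{24-3\ell}\prod_i\vartheta(\tau,a_iz)$ is a Jacobi cusp form of weight $12-\ell$ and index $d$. Its Gritsenko lift is a cusp form of the same weight for the paramodular group $\operatorname{Sp}(V,\psi)$. By \cite[\S8]{GPY} this lift is a Borcherds product, so it vanishes only on Humbert surfaces.

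It therefore gives a non-zero section of the $(12-\ell)$th power of the Hodge line bundle on a semistable cover. Measure orders of vanishing in the coordinate $t$. The order is at least $1$ at each of the $\nu$ points. If $\rk N_v=1$, then $1+N_v/\delta_v$ is a primitive transvection in $\operatorname{Sp}(V,\psi)$, and the Fourier-Jacobi expansion at the corresponding cusp shows that the order is at least $\delta_v$. The sum of the orders is at most $(12-\ell)\lambda\le10\lambda$.
\end{proof}

\section{Local estimates}\label{sec:local}

We fix $v$ and drop it from the notation. For $i\mid n$, write $V_\QQ=U\oplus U'$, where $T^i$ is unipotent on $U$ and $T^i-1$ is invertible on $U'$. Let $N_U$ equal $N$ on $U$ and $0$ on $U'$. Put
\[
\phi(i,n)=\det\left(1-T^i\,\big|\,(T^n-1)U'\right)\cdot\delta(V,nN_U),\qquad o(n)=\frac1n\sum_{i=1}^n\phi(\gcd(i,n),n).
\]

\begin{lemma}\label{lem:orbits}
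The fiber has at most $o(n)$ components of multiplicity $n$. Equality holds for $n\in J$ if $X$ has a $K_v$-point and $V$ is a sum of two $T$-stable lattices of rank two.
\end{lemma}

\begin{proof}
The group $\mu_n$ acts on a torsor under $\Phi(n)$ by affine maps. The fixed set of an affine map is empty or a coset of the fixed set of its linear part. By Proposition~\ref{prop:components} and Burnside's lemma, it is enough to prove that $|\Phi(n)^{T^i}|\le\phi(i,n)$ for $i\mid n$.

The image of $T^n-1$ on $V_\QQ$ is $W\oplus W'$, where $W=NU$ and $W'=(T^n-1)U'$. Let $P=V\cap(W\oplus W')$ and let $P'$ be its projection to $W'$. By (N3), $\Phi(n)=P/(T^n-1)V$. Invariants and coinvariants have the same order, which is therefore $[P:R]$ with
\[
R=(T^i-1)P+(T^n-1)V.
\]
Now $R\cap W'$ contains $(T^i-1)P'$, and $R$ projects onto $nN_UV\subset W$. So
\[
\covol R\le\det(1-T^i|W')\,\covol(P')\,\covol(nN_UV),
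\]
whereas $\covol P=\covol(P')\covol(V\cap W)$. This gives the bound. Equality in the split case is checked on each Kodaira type.
\end{proof}

We now list the possibilities allowed by $\beta<1$. The Kodaira fiber $F$ has jump $(r_F+2)/12$. We name a type by the product of Kodaira fibers with the same jumps and the same rank of $N$. The lattice $V$ need not split, and when $\rk N=1$ the subscript $k=\delta_v$ may be a fraction.

\medskip\noindent
\textbf{(a) Types $I_k\times I_0$, $I_k^*\times I_0$ and $F\times I_0$.} These are the fibers with $b_v=1$. Every component has irregularity one, so $\chi=0$ and $\gamma=m-1+c$. The values of $o(n)$ are Kodaira's numbers of components of multiplicity $n$. For example, they are $1,2,2,2,1,1$ for $II^*$. So $m$ is at most $k$, $k+5$ or $r_F+1$ respectively, which says that $D\ge0$.

If there is no $K_v$-point, the type is starred and the multiplicities have a common prime factor. At least four of Kodaira's components are then missing, so $D\ge4$.

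\medskip\noindent
\textbf{(b) Type $I_k\times F$.} Here $c=3$, and $o(n)$ is $nk$ times its value in (a). So $m\le h_Fk$. If $Q=0$, then
\[
\chi=m\le h_Fk,\qquad D=r_F+k.
\]
If $Q>0$, the jump of $F$ is $1-\frac1n$ and $\mu_n$ has an orbit of length $n$ on $\cX(n)$. As $T$ is trivial on $\Phi(n)=\ZZ/nk$, the generator acts by a translation of order $n$. So $n$ divides the order of the torsor, and all multiplicities equal $n$. Then $m=Q=k$, $\chi=0$ and $D=r_F\ge4$.

\medskip
In the next two cases $T-1$ is invertible on $V_\QQ$, so $c=4$. The group $H^1(K_v,A)$ is a quotient of the coinvariants of $T$ on $V\otimes\QQ/\ZZ$, which vanish. So the torsor is trivial and $\mu_n$ acts linearly on $\Phi(n)$.

\medskip\noindent
\textbf{(c) Type $I_k^*\times F$ with $F=II,III,IV$.} An irregular component would need $n\in J$ and an orbit length both divisible by the order of the monodromy of $F$. For $n=4,6$ the generator then acts on $\Phi(n)$ by $-1$, so the orbits are too short. For $n=3$, $\Phi(3)$ is a $2$-group with $T^3=1$ and $(T+1)^2=0$, so $T$ acts trivially. Hence $Q=0$, $\chi=m+1$, and we find
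\[
\begin{array}{c|l|l|c|c}
F&J&o(n)&\chi\le&D\\ \hline
II&1,2&4,\ 3k+1&3k+6&k+6\\
III&1,2,4&8,\ 4k+2,\ 2k+1&6k+12&k+7\\
IV&1,2,3,4,6&12,\ 3k+3,\ 4,\ 6k+3,\ 3k+1&12k+24&k+8
\end{array}
\]

\medskip\noindent
\textbf{(d) $N=0$ and both jumps non-zero.} Either both jumps are Kodaira jumps, or the eigenvalues of $T$ are the primitive roots of unity of order $5$, $8$, $10$ or $12$.

An irregular component requires $n\alpha_i\in\ZZ$ for exactly one $i$, and an orbit length divisible by the denominator of $\alpha_i$. In that situation $\Phi(n)$ is a quotient of the component group of the other Kodaira type after base change. That group has at most one non-trivial orbit. Such an orbit has length $2$ when $T$ has order $4$ and $n\equiv2\pmod 4$, or order $6$ and $n\equiv\pm2\pmod 6$. It has length $3$ when $T$ has order $6$ and $n\equiv 3\pmod 6$. There are no other cases. This gives the bounds on $Q$ below.

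The last two columns are computed at the upper bounds for $m$ and $Q$. Lowering $Q$ by one raises both $\chi$ and $D$ by one.
\[
\renewcommand{\arraystretch}{1.1}
\begin{array}{c|l|l|c|c|c}
\alpha_1,\alpha_2&J&o(n)&Q\le&\chi&D\\ \hline
1/6,\,1/6&1&1&0&3&3\\
1/6,\,1/4&1&2&0&3&3\\
1/6,\,1/3&1&3&0&4&4\\
1/4,\,1/4&1&4&0&6&5\\
1/4,\,1/3&1&6&0&7&5\\
1/3,\,1/3&1,3&9,1&0&12&7\\
1/6,\,1/2&1,2&4,2&1&6&5\\
1/4,\,1/2&1,2,4&8,3,1&1&12&6\\
1/3,\,1/2&1,2,3,4,6&12,3,4,3,1&0&24&8\\
1/6,\,2/3&1,2,3,6&3,6,2,1&1&12&7\\
1/6,\,3/4&1,2,3,4,6,7,8,12&2,7,4,2,3,2,2,1&0&24&9\\
1/4,\,2/3&1,2,3,4,5,6,8,9,12&6,9,2,3,6,3,3,2,1&0&36&9\\ \hline
1/10,\,3/10&1&1&0&2&2.8\\
1/12,\,5/12&1&1&0&2&4\\
1/8,\,3/8&1&2&0&3&4\\
1/5,\,2/5&1&5&0&6&5.2\\
1/12,\,7/12&1,2&1,1&0&3&6\\
1/8,\,5/8&1,2&2,3&0&6&7\\
1/10,\,7/10&1,2,3&1,3,1&0&6&7.6\\
1/5,\,3/5&1,2,5&5,5,1&0&12&7.6
\end{array}
\]

\medskip\noindent
\textbf{(e) $\rk N=2$ and $\beta=0$.} Here $J=\{1\}$, $c=2$, $\gamma=1$, $\chi=\delta_v$ and $D=\kappa-1$.

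\medskip\noindent
\textbf{(f) $\rk N=2$ and $\beta=\frac12$.} Here $J=\{1,2\}$, $c=3$, $\gamma=2$, $o(1)=4k_v$ and $o(2)=2\delta_v+2k_v$. So $\chi\le2\delta_v+6k_v$ and $D=\kappa+4$.

\medskip
The first values of $\Psi$ are
\[
\Psi(0),\dots,\Psi(9)=0,1,2,4,6,9,12,18,24,36,
\]
and $\Psi(D)=30(D-8)$ for $D\ge10$. Comparing with the list above gives the following.

\begin{proposition}\label{prop:local}
Every singular fiber has $\chi_v\ge0$, $D_v\ge0$ and $\epsilon_v\ge1$. Outside type (e) we have $\epsilon_v\ge c_v$. In types (a)--(d) we have $\chi_v\le\Psi(D_v)$.
\end{proposition}

(For $I_k\times II$, the inequality $\epsilon_v\geq c_v$ uses $k\ge m\ge1$.) Theorem~\ref{thm:24} now follows from \eqref{eq:budget}, and the lower bound in \eqref{eq:main} follows from Proposition~\ref{prop:hodge}.

\section{Proof of the main inequality}\label{sec:proof}

Write $j=h^{2,1}(X)$. We must show that $j\le19$ and $\sum\chi_v\le\Psi(19-j)$. We will repeatedly use the fact that a non-negative function $P$ is superadditive when $P(D)/D$ is non-decreasing.

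The space $NS(A)_\QQ$ consists of the symmetric elements of $\operatorname{End}(A)_\QQ$. Each non-scalar one generates $\QQ\times\QQ$ or a real quadratic field. If $\rho\ge3$, the discriminant is a definite form of rank at least two on the traceless elements, so it takes a non-square value. There are thus three cases.

\subsection*{Case I: $\rho=1$.}
Let $\Psi_1(D)$ be the maximum of
\[
2D,\qquad\Psi(D),\qquad 0.351(D+1)^2\ \ (\text{for }D\ge1),\qquad 0.701(D-4)^2+6(D-4)\ \ (\text{for }D\ge4).
\]
Then $\Psi_1(D)/D$ is non-decreasing. Every singular fiber satisfies $\chi_v\le\Psi_1(D_v)$, whatever the value of $\rho$: the first and third terms cover type (e), and the fourth covers type (f).

By \eqref{eq:budget}, $j\le18$ and $\sum\chi_v\le\lfloor\Psi_1(18-j)\rfloor$. We have
\[
\begin{array}{c|cccccccccc}
n&0&1&2&3&4&5&6&7&8&9\\ \hline
\lfloor\Psi_1(n)\rfloor&0&2&4&6&8&12&17&24&35&47\\
\Psi(n+1)&1&2&4&6&9&12&18&24&36&60
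\end{array}
\]
For $9\le n\le18$, convexity and a check at the endpoints give $\Psi_1(n)\le30(n-7)=\Psi(n+1)$. This finishes Case I.

\subsection*{Case II: $\rho=2$ and $A$ contains elliptic curves $E_1,E_2$ over $K$.}
Let $p_v$ and $p_v'$ be the pole orders of the $j$-invariants of $E_1$ and $A/E_1$. Then $\sum(p_v+p'_v)=12\lambda$. By Lemma~\ref{lem:lattice}(2), $\delta_v\le p_v+p'_v$ if $\rk N_v=1$, and $\delta_v\le p_vp'_v$ if $\rk N_v=2$. Therefore \eqref{eq:budget} remains true if we redefine $\kappa_v=p_v+p_v'$ in types (e) and (f). We call the resulting defects the \emph{split defects}. Their sum is at most $19-j$.

In type (e) we now have $\chi_v\le\lfloor(D_v+1)^2/4\rfloor\le\Psi(D_v)$, since $D_v$ is an integer between $1$ and $19$.

In type (f), let the two Kodaira types be $I_p$ and $I_{p'}^*$. Lemma~\ref{lem:lattice}(2) gives $k_v\le p$, so
\[
\chi_v\le2p(p'+3),\qquad D_v=p+p'+4.
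\]
For $D_v=6,7,8,9$ the bound is at most $8,16,24,32$. For $10\le D_v\le 19$ it is at most $(D_v-1)^2/2\le\Psi(D_v)$.

Thus $\chi_v\le\Psi(D_v)$ for all $v$, and superadditivity finishes Case II.

\subsection*{Case III: a real quadratic field acts on $A$ up to isogeny.}
The field acts on the semi-Abelian reduction, commuting with inertia. It cannot act on an elliptic curve or a one-dimensional torus. So every singular fiber is of type (e), or of type (d) with equal jumps, or of type (d) in the lower part of the table.

Put $y_v=\epsilon_v/1.69$. In all these types $\gamma_v\le\min(2,y_v)$ and $\chi_v\le y_v^2$. We have $\sum y_v\le14.21$ and $\sum\gamma_v=j+7-\rho$. Hence $j\le\rho+7$, and each $y_v$ is at most $14.21-(j+5-\rho)$. So
\[
\sum_v\chi_v\le14.21\,(9.21+\rho-j).
\]
If $\rho\le3$, then $j\le10$ and this is less than $\Psi(19-j)$. If $\rho=4$, then $A_{\overline K}$ is constant and type (e) does not occur. Then $\gamma_v\le\epsilon_v/2.4$, so $j\le7$, and the same conclusion holds.

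This completes the proof of \eqref{eq:main}. Note that in Case III we always have $j\le10$ and $\sum\chi_v<188$.

\section{The extremal threefolds}\label{sec:ends}

In Case II, the Hodge line bundles of $E_1$ and $E_2$ have degrees summing to $2$. Neither curve is constant, because $b_1(X)=0$. So their minimal models $S_1,S_2$ are rational elliptic surfaces.

\begin{lemma}\label{lem:product}
In Case II, suppose that $A=E_1\times E_2$ and that $X$ has a $K_v$-point for every $v$. Then $X$ is birational over $\PP^1$ to $Y=S_1\times_{\PP^1}S_2$. Moreover there is no point where one surface has a fiber $I_1$ or $II$ and the other has a fiber $I_1$, $I_2$, $II$ or $III$.
\end{lemma}

\begin{proof}
The Tate-Shafarevich group of $E_i$ is the Brauer group of $S_i$, which is zero. This gives the first claim.

Over a Zariski neighborhood of a point as in the statement, $Y$ is singular, with isolated $cA$ singularities and trivial canonical bundle. It is factorial there. Indeed, $\operatorname{Hom}(E_1,E_2)=0$ and one of the two fibers is irreducible, so every Weil divisor is linearly equivalent to a sum of pullbacks from $S_1$ and $S_2$. Thus $X$ and $Y$ are minimal models over this neighborhood. They are related by flops, which preserve smoothness \cite{Flops}. This is a contradiction.
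\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ends}(1)]
Suppose that $j\ge17$. The Kuranishi space of $X$ is smooth of dimension $j$. Since $H^2(X,\mathcal O_X)=0$, small deformations are projective and $f$ deforms with them \cite{KollarDef}.

Near a general point $X'$ of this space, the number $r$ of singular fibers and the monodromy are constant. Send a deformation to its set of critical values modulo $PGL_2$, together with the period of one smooth fiber. The target has dimension $\max(r,3)$. By the theorem of the fixed part, these data determine $A$. There are countably many torsors under $A$ with good reduction off the given points. Each has countably many minimal models, and each model occurs countably often in the Kuranishi space. So our map has countable fibers, and $r\ge17$.

We examine $X'$, which is not in Case III. Suppose it is in Case I. By \eqref{eq:budget}, $\sum(\epsilon_v-1)\le7$. So at most one point has $\beta_v\ge\frac12$. Some point has $\epsilon_v<1.69$, and is therefore of type $I_1\times I_0$. Thus Proposition~\ref{prop:10} applies.

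A non-zero $\beta_v$ is at least $\frac16$, so $6\beta_v\le\epsilon_v-1$. Hence $\sum\beta_v\le\frac76$ and $\lambda\ge\frac56$. Using $\gamma_v\le\epsilon_v$ in types (a)--(d) and the values of $\gamma_v$ in (e) and (f), we get
\[
j+6=\sum\gamma_v\le12\sum\beta_v+10\lambda=24-2\lambda<23,
\]
a contradiction.

So $X'$ is in Case II. Let $G=E_1\cap E_2$. The Euler numbers of the singular fibers of $E_1$, $E_2$, $E_1/G$ and $E_2/G$ add up to $48$. As $r\ge17$, they add up to at most $2$ at some singular point. There we may suppose that $E_1$ and $E_1/G$ have type $I_1$ and that $E_2$ has good reduction. Then $G$ is unramified, so it is a subgroup $\mu_m$ of the Tate curve $E_1$, and the quotient has type $I_m$. Thus $G=0$.

The image of $H^2(X,\QQ)$ in the cohomology of a smooth fiber is invariant under deformation. We have shown that it is spanned by two integral isotropic classes with intersection number one. So $X$ itself is in Case II, with $A=E_1\times E_2$.

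The split defects of $X$ sum to at most $2$. By Section~\ref{sec:local}, each singular fiber is either of type (a) with a $K_v$-point, or one of
\[
I_1\times I_1,\quad I_1\times I_2,\quad I_1\times II,\quad I_2\times II,\quad I_1\times III .
\]
These five have $J_v=\{1\}$, so they also have $K_v$-points. Lemma~\ref{lem:product} applies and excludes them. Thus $Y$ is a Schoen manifold, and birational CY3s have the same Hodge numbers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ends}(2)]
Suppose that $\sum\chi_v\ge267$. We are in Case I or II, so the defects of Section~\ref{sec:height} satisfy $\sum D_v\le19$.

Since $\Psi_1(15)=14\cdot15$ and $14\cdot19=266$, some point $w$ has $D_w>15$. The other fibers contribute at most $\lfloor\Psi_1(4)\rfloor=8$, so $\chi_w\ge259$. For $D_w\le19$, every type other than $I_k\times II^*$ has $\chi_w<248$. So $w$ has this type, with $30k\ge259$.

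The polynomials $(x-1)^2$ and $x^2-x+1$ are coprime over $\ZZ$. Hence $V$ is the direct sum of the two corresponding $T_w$-stable lattices. In particular $k$ is an integer, and $k\ge9$. The other fibers have total weight at most $5$, so they have $\beta_v<\frac12$. By Proposition~\ref{prop:hodge} they satisfy $\sum_{v\ne w}c_v\ge5$.

In Case I, Proposition~\ref{prop:10} applies. The $\nu$ fibers of type (e) have $c_v=2$. The remaining fibers $v\neq w$ have $10\beta_v+\kappa_v\ge\frac56\epsilon_v\ge\frac56c_v$. By \eqref{eq:lambda},
\[
20\ge\tfrac{25}3+9+\nu+\tfrac56\max(5-2\nu,0).
\]
This fails for every integer $\nu\ge0$.

So we are in Case II, and the splitting of $V$ shows that $A=E_1\times E_2$. The rational surfaces $S_1,S_2$ have fibers $II^*$ and $I_k$ at $w$. Thus $k=9$, and all their other singular fibers are irreducible.

There is a $K_v$-point for $v\ne w$, since $J_v=\{1\}$. There is also one at $w$: if the multiplicities had a common prime factor, we would have $m_w\le18k<259$. By Lemma~\ref{lem:product}, $X$ is birational to $S_1\times_{\PP^1}S_2$, and $w$ is the only common critical value. The Hodge numbers are computed in Appendix~\ref{app}.
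\end{proof}

For $h^{2,1}\ge2$, the bound $h^{1,1}\le272$ follows from \eqref{eq:main}. For $h^{2,1}\le1$, Theorem~\ref{thm:ends}(2) gives $h^{1,1}\le266+h^{2,1}$. Theorem~\ref{thm:ends}(1) excludes $h^{2,1}=17,18$. To finish the proof of Theorem~\ref{thm:main}, it remains to exhibit the examples.

\appendix
\section{Fiber products attaining the bounds}\label{app}

Let $S_1,S_2$ be rational elliptic surfaces with section whose only common critical value is $0$. We arrange that both are smooth over $\infty$. All the fiber types used below occur on such surfaces \cite{Persson}.

Suppose the fibers at $0$ are $I_p$ and $I_{p'}$ with $p,p'\ge2$. Blowing up the components of the fiber in turn gives a projective small resolution of $S_1\times_{\PP^1}S_2$ \cite{Schoen}.

Suppose instead that they are $F$ and $I_k$, where $F=I_0^*,IV^*,II^*$ has jump $1-\frac1n$ with $n=2,3,6$. Let $S_i'$ be the minimal model of the base change of $S_i$ by $t=s^n$. Then $Y'=S_1'\times_{\PP^1}S_2'$ is smooth and projective. Its quotient by $\mu_n$ agrees with $S_1\times_{\PP^1}S_2$ away from $0$. By (N1), the invariant $3$-form has no zero or pole near $s=0$. So $Y'/\mu_n$ has trivial canonical bundle and Gorenstein quotient singularities, and the $\mu_n$-Hilbert scheme is a projective crepant resolution \cite{BKR}.

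In both situations we obtain an Abelian fibered CY3 with $\rho=2$. Equality holds in Lemma~\ref{lem:orbits}, so the fibers away from $0$ have $D_v=\chi_v=0$. Equality also holds in \eqref{eq:budget} for the split defects. Hence
\[
(19-h^{2,1},\ h^{1,1}-h^{2,1})=\begin{cases}(p+p'-1,\ pp')&\text{for }I_p\times I_{p'},\\(r_F+k,\ h_Fk)&\text{for }F\times I_k.\end{cases}
\]
The table in Theorem~\ref{thm:main} is realized by the following fibers at $0$, and by a Schoen manifold for $h^{2,1}=19$.
\[
\begin{array}{c|c|c}
h^{2,1}&\text{fiber}&h^{1,1}\\ \hline
11-k,\quad 2\le k\le9&II^*\times I_k&29k+11\\
10,\ 11&IV^*\times I_3,\ \ IV^*\times I_2&46,\ 35\\
12,\ 13&I_0^*\times I_3,\ \ I_0^*\times I_2&30,\ 25\\
14,\ 15,\ 16&I_3\times I_3,\ \ I_3\times I_2,\ \ I_2\times I_2&23,\ 21,\ 20
\end{array}
\]
Finally, the values $h^{2,1}=0$ and $1$ are attained by Schoen's projective small resolutions of the fiber square of a semistable rational elliptic surface with four and five singular fibers respectively.

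\end{document}
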